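\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{criterion}[theo]{Criterion}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{fact}[theo]{Fact}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cG}{\mathcal G}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fq}{\mathfrak q}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}

\title{\bf Recurrence of random walks on real algebraic homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

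\begin{document}
\maketitle

\begin{abstract}
We determine which algebraic homogeneous spaces $G/H$ of connected real algebraic groups carry a recurrent spread out random walk. Such a walk exists if and only if some diagonalizable one-parameter subgroup has an attracting manifold of fixed points with at most quadratic growth. On all other spaces, every spread out walk is transient. We also find the largest possible expected number of returns up to time $N$: it has order $N$, $\sqrt N$, $\ln N$ or $1$. No moment condition, invariant measure or semisimplicity is assumed. In particular, we classify the connected algebraic groups of matrices which support a recurrent spread out affine recursion $X_n=A_nX_{n-1}+B_n$.
\end{abstract}

\noindent Keywords: affine recursion, homogeneous space, recurrence, induced random walk, anti-concentration

\noindent MSC 2020: 60B15, 60J05, 22F30.

\section{Introduction}

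Let $G$ be a connected real algebraic group, $H$ an algebraic subgroup and $X=G/H$, with base point $x_0$. Given independent random elements $g_1,g_2,\dots$ of $G$ with law $\mu$, the random walk on $X$ started at $x$ is
\[
X_n^x=g_n\cdots g_1x .
\]
It is \emph{recurrent} if there is a compact set which, for every $x$, is almost surely visited infinitely often. It is \emph{uniformly transient} if, for every compact $K\subset X$, the quantity
\[
\cG_N^\mu(K):=\sup_{x\in X}\sum_{n=0}^N\PP(X_n^x\in K)
\]
is bounded in $N$. The measure $\mu$ is \emph{spread out} if one of its convolution powers is not singular with respect to Haar measure.

The basic example is $G=L\ltimes\RR^d$ and $H=L\subset {\rm GL}(d,\RR)$, where the walk is the affine recursion $X_n=A_nX_{n-1}+B_n$. Aoun, Brofferio and Peign\'e \cite{ABP} proved that it is recurrent in the critical case for four classes of matrices. They also gave two transient critical recursions in the plane, whose transience comes from the shape of the group $L$. In this article we find all obstructions of this kind, for all algebraic homogeneous spaces.

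Call $Z\in\fh$ a \emph{semi-contraction} if it is diagonalizable over $\RR$ and $\ad Z$ has no positive eigenvalue on $\fg/\fh$. The value $Z=0$ is allowed. Let $C_Z$ be the identity component of the centralizer of $Z$ in $G$ and put $Y_Z=C_Zx_0$. The flow $\exp(tZ)$ fixes $Y_Z$ pointwise and contracts the transverse directions. We say that $Y_Z$ has \emph{growth at most $k$} if it carries a nonzero $C_Z$-invariant Radon measure $m$ with $m(\Omega^nx_0)=O(n^k)$, where $\Omega$ is a compact neighbourhood of the identity in $C_Z$. Set
\[
k(X):=\min\bigl\{k\in\{0,1,2\}: Y_Z\text{ has growth at most $k$ for some semi-contraction }Z\bigr\},
\]
with $\min\emptyset=\infty$. Finally let $u_k(N)=\sum_{n=0}^N(n+1)^{-k/2}$, which has order $N$, $\sqrt N$, $\ln N$ for $k=0,1,2$.

\begin{theo}\label{main}
Let $X=G/H$ be as above.
\begin{enumerate}
\item If $k(X)=\infty$, every spread out walk on $X$ is uniformly transient.
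\item If $k(X)=k\le 2$, some measure $\mu$ with a smooth compactly supported density defines a recurrent walk on $X$, with $\cG_N^\mu(K)\ge c\,u_k(N)$ for some compact $K$ and some $c>0$.
\item If $k(X)=k\le2$, then $\cG_N^\mu(K)=O(u_k(N))$ for every spread out $\mu$ and every compact $K$.
\end{enumerate}
\end{theo}

So a space carries a recurrent spread out walk only when it can be contracted onto a manifold small enough for P\'olya's recurrence. When $k(X)=1$ or $2$, no spread out walk has a stationary probability measure, by assertion 3. The number $k(X)$ can be computed in the Lie algebra (Proposition \ref{equiv}). For affine recursions the answer is as follows.

\begin{coro}\label{affine}
Let $L\subset{\rm GL}(d,\RR)$ be a connected algebraic group. There is a recurrent affine recursion with a spread out law on $L\ltimes\RR^d$ if and only if the Lie algebra of $L$ contains a matrix $Z$, diagonalizable over $\RR$, such that
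\begin{enumerate}
\item the eigenvalues of $Z$ are nonpositive and $\dim\ker Z\le2$;
\item the centralizer of $Z$ in $L$ acts on $\ker Z$ through a bounded group.
\end{enumerate}
Otherwise $|X_n^x|\to\infty$ almost surely, for every $x$ and every spread out law on $L\ltimes\RR^d$.
\end{coro}

For trivial $H$, the question goes back to Guivarc'h, Keane and Roynette \cite{GKR} and was settled by Baldi \cite{Ba}: a connected Lie group is recurrent exactly when its growth is at most quadratic. See \cite{GR} for closed linear groups. On homogeneous spaces with an invariant measure, Hennion and Roynette \cite{HR} proved a dichotomy between recurrence and transience for spread out walks. Deciding which spaces are recurrent has since been studied through their growth, by Schott for nilpotent groups \cite{Sc}, by Hebisch and Saloff-Coste for groups of polynomial growth \cite{HS}, and by Prohaska for discrete stabilizers \cite{Pr}.

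Without an invariant measure, the growth of $X$ no longer decides. Affine spaces of all dimensions carry recurrent walks, in the contractive case \cite{BP} and in the critical case \cite{BBE,ABP}; recent work on the latter concerns the invariant measure \cite{ABP2,GMX}. Benoist and Bru\`ere \cite{BB} treated stationary probability measures on affine Grassmannians. The result closest to ours is due to Bru\`ere \cite{Br}. For semisimple $G$ and Zariski dense $\mu$ with an exponential moment, she proved that the walk is recurrent if and only if $H$ contains a conjugate of $A'N$. Here $N$ is maximal unipotent, $A'$ has codimension at most two in a maximal split torus, and the Lie algebra of $A'$ contains the Lyapunov vector. To our knowledge, no classification was known for general algebraic groups, or even for solvable ones. Unlike \cite{ABP} and \cite{Br}, we do not treat laws all of whose powers are singular, and when $k(X)\le 2$ we do not determine which individual laws are recurrent.

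The main part of Theorem \ref{main} is the transience. The manifold $Y_Z$ is in general neither a quotient nor a fibre of $X$, and without moments there are no Lyapunov exponents to work with. Two tools replace them. The first is an inequality for walks induced on subgroups: their mean Jacobian is at most one (Lemma \ref{induce}). By convexity, it forces the nonzero weights of the isotropy representation into an open half-space. This recalls the unimodularity of recurrent groups \cite{GKR,GR} and Varopoulos' condition on the convex hull of the roots \cite{Va}. The second tool is a polynomial extrapolation. The position of the walk depends polynomially on a small perturbation along $\exp(\RR Z)$, so it can be compared with the position obtained after projecting all the way onto $Y_Z$, even if the walk never comes near $Y_Z$.

Section \ref{seccrit} gives an algebraic criterion for the existence of a recurrent walk. Section \ref{secnec} shows that its hypotheses are necessary, except for one step which is postponed to Section \ref{secshear}. Section \ref{secappl} contains the proofs of Theorem \ref{main} and Corollary \ref{affine}, and examples.

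\subsection{Tools and notations}

An \emph{algebraic group} is an open subgroup of the group of real points of a linear algebraic group. We fix an embedding $G\subset{\rm GL}(\ell,\RR)$, and denote Lie algebras by gothic letters. A \emph{split torus} is a connected algebraic group which is diagonalizable over $\RR$. A \emph{triangular group} is a connected algebraic group which is triangularizable over $\RR$. It is simply connected and of the form $A\ltimes U$, with $A$ a split torus and $U$ unipotent. A \emph{character} is a continuous homomorphism to $(0,\infty)$. For closed subgroups $Q\subset Q'$ we define a character of $Q$ by
\[
\Delta_{Q'/Q}(q)=\bigl|\det\bigl(\Ad q\,|\,\fq'/\fq\bigr)\bigr| .
\]
We use the following standard structure theory, see \cite{BT}.
\begin{itemize}
\item In an algebraic group, the maximal split tori are conjugate, and the maximal triangular subgroups are conjugate and cocompact. Orbits of algebraic actions are locally closed.
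\item A maximal triangular subgroup $S=A\ltimes U$ of $G$ is the preimage of the factor $AN$ in an Iwasawa decomposition of the reductive quotient of $G$. The nonzero weights of $\fa$ on $\fg/\fs$ are the negative restricted roots of this quotient.
\item For a simple root $\alpha$, let $Q_\alpha\supset S$ be the preimage of the parabolic subgroup whose Levi factor has $\alpha$ as its only simple root. The differential of $\ln\Delta_{Q_\alpha/S}$ on $\fa$ is a negative multiple of $\alpha$.
\item The preimage $P_{\min}\supset S$ of the minimal parabolic subgroup has $S$ as its only maximal triangular subgroup. It contains the centralizer of any element of $\fa$ on which all simple roots are positive.
\end{itemize}

{\bf Throughout, $T$ is a maximal split torus of $H$.} A superscript $T$ denotes the centralizer of $T$, as in $G^T$ or $\fg^T$. We call $Z\in\ft$ \emph{generic} if its eigenvalues on $\RR^\ell$ are integers and it separates the weights of $\ft$ on $\RR^\ell$. Its centralizer in $G$ is then $G^T$. Every nonempty open cone of $\ft$ contains a generic element.

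We write $\mu(\chi)=\int\chi\,d\mu$. The letters $c,C$ denote positive constants which may change from line to line.

\begin{defi}
Let $u=(u(N))_{N\geq0}$ be a sequence with $u(N)\ge1$. The pair $(X,\mu)$ \emph{exceeds} $u$ if $\sup_N\cG^\mu_N(K)/u(N)=\infty$ for some compact $K\subset X$.
\end{defi}

Exceeding the constant sequence $1$ means not being uniformly transient. Let $H'\subset H$ be a closed subgroup. If $(G/H',\mu)$ exceeds $u$, so does $(G/H,\mu)$. The converse holds when $H/H'$ is compact, because the projection is then proper.

\section{A criterion for recurrence}\label{seccrit}

We introduce two hypotheses. By conjugacy they do not depend on the choice of $T$.

\medskip
\noindent{\bf W} (\emph{Weights}). There is $Z\in\ft$ on which every nonzero weight of $\ft$ on $\fg/\fh$ is negative.

\smallskip
\noindent{\bf N}$(k)$ (\emph{Neutral part}). The group $G^T$ has a unique maximal triangular subgroup $S_*$. The subalgebra $\fh\cap\fs_*$ has codimension $k$ in $\fs_*$ and contains $[\fs_*,\fs_*]$.

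\medskip
Under {\bf N}$(k)$, the group $S_*$ is normal and cocompact in $G^T$, so $G^T=M\ltimes S_*$ with $M$ compact.

\begin{criterion}\label{crit}
Assume {\bf W} and {\bf N}$(k)$ with $k\le2$. Then some $\mu$ with a smooth compactly supported density defines a recurrent walk on $X$, with $\cG_N^\mu(K)\ge c\,u_k(N)$ for some compact $K$.
\end{criterion}

\begin{proof}
We perturb a large power of $e^Z$, and then centre the walk by a fixed point argument.

\smallskip\noindent\emph{Step 1: coordinates.} Take a generic $Z$ as in {\bf W}. Let $N^\pm$ be the connected subgroups of $G$ whose Lie algebras are the sums of the eigenspaces of $\ad Z$ with positive, respectively negative, eigenvalue. By {\bf W} we have $N^+\subset H$. Put
\[
Q=S_*\ltimes N^+,\qquad P=G^T\ltimes N^+=M\ltimes Q,\qquad W=\fs_*/([\fs_*,\fs_*]+\ft).
\]
Let $\psi:Q\to W$ be the natural homomorphism, which is $M$-equivariant, and let $W_0$ be the image of $\fh\cap\fs_*$ in $W$. For $q\in Q$, the point $qx_0$ is a continuous function of the class of $\psi(q)$ in $W/W_0\cong\RR^k$. Averaging over $M$ gives a homomorphism to the space $W^M$ of fixed vectors:
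\[
\phi:P\to W^M,\qquad \phi(mq)=\int_M m'\psi(q)\,dm' .
\]
The map $N^-\to G/P$ is an open embedding; let $s$ be its inverse. When $b$ and $gb$ lie in $N^-P/P$, define $\sigma(g,b)\in P$ by $g\,s(b)=s(gb)\sigma(g,b)$. For $\gamma\in G^T$ we have $s(\gamma b)=\gamma s(b)\gamma^{-1}$, hence $\sigma(\gamma,b)=\gamma$.

Let $F_i\subset\RR^\ell$ be the sum of the eigenspaces of $Z$ for its $i$ largest eigenvalues. The stabilizer in $G$ of the flag $(F_i)$ consists of the $g$ for which $e^{-tZ}ge^{tZ}$ converges as $t\to+\infty$, so it equals $P$. Therefore $P$ is the stabilizer of the line $\RR w_0=\bigotimes_i\wedge^{\dim F_i}F_i$ in $\bigotimes_i\wedge^{\dim F_i}\RR^\ell$. Let $V$ be the span of $Gw_0$. The largest eigenvalue of $Z$ on $V$ is simple, with eigenvector $w_0$. Choose a scalar product making the eigenspaces orthogonal, and let $\Pi$ be the orthogonal projection on $\RR w_0$. Set
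\[
\mathcal K=\{w\in V:|w-\Pi w|\le\delta|w|\},\qquad D=\{gP:gw_0\in\mathcal K\}.
\]
Orbits are locally closed, so we can fix $\delta\le1/4$ such that $D$ is a compact neighbourhood of the base point in $N^-P/P$.

\smallskip\noindent\emph{Step 2: a family of walks.} Let $\Omega$ be a compact neighbourhood of the identity, so small that for $\omega\in\Omega$ and $b\in D$,
\[
\|\omega-1\|_V\le\delta/10,\qquad \omega b\in N^-P/P,\qquad|\phi(\sigma(\omega,b))|\le1 .
\]
Let $\omega$ be random, with a smooth density which is supported in $\Omega$ and positive at the identity. Let $m$ be independent and uniform on $M$. Lift $W^M$ linearly to $\fs_*$. For $v$ in the closed unit ball of $W^M$, let $\mu_v$ be the law of
\[
g=\omega\gamma,\qquad\gamma=e^{tZ}e^{v}m .
\]
Let $\lambda$ be the eigenvalue of $\gamma$ on $w_0$ and put $\tilde g=g/\lambda$, acting on $V$. As $t\to\infty$, $\gamma/\lambda$ tends to $\Pi$ uniformly in $v$ and $m$. For large $t$ we thus have $\|\tilde g-\Pi\|\le\delta/4$, and $\gamma D$ lies in any prescribed neighbourhood of the base point, in particular in $D$. The first property gives
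\[
w\in\mathcal K\ \Rightarrow\ \tilde gw\in\mathcal K\text{ and }|\tilde gw|\ge\tfrac12|w|,
\qquad\qquad
\tilde gw\notin\mathcal K\ \Rightarrow\ |\tilde gw|\le\tfrac14|w| .
\]
Given $(g_n)_{n\ge2}$, the vectors $w$ with $|\tilde g_n\cdots\tilde g_2w|=O(4^{-n})$ form a subspace which does not contain $w_0$. All other vectors are eventually mapped into $\mathcal K$. Since $G$ is connected and $g_1$ has a density, the vector $g_1\xi_0w_0$ almost surely avoids a given proper subspace, for any $\xi_0\in G$. So the walk $\xi_n=g_n\cdots g_1\xi_0$ almost surely enters $s(D)P$ and stays there. We may assume that it starts there, and write
\[
\xi_n=s(b_n)m_nq_n,\qquad b_n\in D,\ m_n\in M,\ q_n\in Q .
\]

For $b\in D$ and $m_0\in M$ we have $g\,s(b)m_0=\omega\,s(\gamma b)\,\gamma m_0$. Here $\gamma m_0$ has the law of $\gamma$, and $s(\gamma b)$ is close to the identity. Fixing $t$ large, we obtain $\epsilon>0$ and an absolutely continuous probability measure $\nu$ on $G$ such that
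\begin{equation}\label{doeblin}
\mu_v*\delta_{s(b)m_0q}\ge\epsilon\,\nu*\delta_q\qquad(b\in D,\ m_0\in M,\ q\in Q).
\end{equation}

\smallskip\noindent\emph{Step 3: centring.} By \eqref{doeblin}, the Markov chain $(b_n,m_n)$ satisfies Doeblin's condition. It commutes with right translations by $M$, so its unique stationary law has the form $\pi_v\otimes dm$. By uniqueness and compactness, $\pi_v$ depends continuously on $v$.

If $\sigma(g_{n+1},b_n)=m'q'$, then $\psi(q_{n+1})-\psi(q_n)=m_n^{-1}\psi(q')$. These increments are bounded. Since $\sigma(\omega\gamma,b)=\sigma(\omega,\gamma b)\gamma$ and $\phi(\gamma)=v$, the law of large numbers gives, almost surely,
\[
\frac{\psi(q_n)}n\longrightarrow v+\beta(v),\qquad \beta(v):=\int\EE\,\phi(\sigma(\omega,\gamma b))\,d\pi_v(b).
\]
The map $\beta$ is continuous and $|\beta|\le1$. Brouwer's theorem provides $v$ with $v+\beta(v)=0$. We take $\mu=\mu_v$.

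\smallskip\noindent\emph{Step 4: recurrence.} Using \eqref{doeblin}, realize the walk so that at each time $n$, with probability $\epsilon$ independently of the past, $\xi_{n+1}$ is drawn from $\nu*\delta_{q_n}$. Let $\tau_1<\tau_2<\cdots$ be these times. The construction commutes with right translations by $Q$, so $\psi(q_{\tau_j})$ is a random walk with independent, identically distributed increments. They are bounded by $C(\tau_{j+1}-\tau_j)$, they are centred by Step 3, and their law has an absolutely continuous part.

By the Chung--Fuchs theorem, the image of this walk in $W/W_0\cong\RR^k$ visits the unit ball infinitely often, from any starting point. At these times $\xi_nx_0$ lies in a fixed compact set $K$, which proves recurrence. By the local limit theorem, a visit at step $j$ has probability at least $cj^{-k/2}$ for large $j$. Moreover $\PP(\tau_j>N)\le e^{-cN}$ for $j\le\epsilon N/2$. Summing over these $j$ gives the lower bound on $\cG^\mu_N(K)$.
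\end{proof}

\section{Necessity of the hypotheses}\label{secnec}

\begin{prop}\label{nec}
Let $\mu$ be spread out and not uniformly transient on $X$. Then {\bf W} holds, {\bf N}$(k)$ holds for some $k\le2$, and $\cG^\mu_N(K)=O(u_k(N))$ for every compact $K$.
\end{prop}

Choose a maximal triangular subgroup $H_0$ of $H$ containing $T$, and a maximal triangular subgroup $S=A\ltimes U$ of $G$ containing $H_0$, with $T\subset A$. Then $H_0=T\ltimes(H_0\cap U)$ and $\fh\cap\fs=\fh_0$. Take connected normal subgroups
\[
\{e\}=U_0\subset U_1\subset\dots\subset U_r=U
\]
of $S$ with $\dim U_j=j$. Let $E_j\in\fu_j\setminus\fu_{j-1}$ be an eigenvector of $A$, and let $\chi_j$ be the character by which $S$ acts on $\fu_j/\fu_{j-1}$. Put
\[
H_j=H_0U_j,\qquad J=\{j:H_j\ne H_{j-1}\},\qquad J_0=\{j\in J:\chi_j=1\text{ on }T\}.
\]
We have $S/H_r=A/T$. For $j\in J$, the spaces $\fh_j/\fh_{j-1}$ and $\fu_j/\fu_{j-1}$ are isomorphic, so $\Delta_{H_j/H_{j-1}}=\chi_j$ on $H_{j-1}$. In this section and in Section \ref{secshear},
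\[
k:=\dim\fs^T/\fh_0^T=\dim A/T+|J_0| .
\]

\subsection{On induced walks}

As in the proof of the criterion of \cite{ABP}, which follows \'Elie, we observe the walk along stopping times with independent increments. Ours come from Nummelin's splitting \cite{Nu}.

\begin{lemma}\label{induce}
Let $H\subset Q\subset G$ be algebraic groups. Let $\mu$ be spread out on $G$, and assume that $(G/H,\mu)$ exceeds $u$. There is a neighbourhood $\mathcal V$ of the identity in $Q$ with the following property. For every probability measure $\theta$ supported in $\mathcal V$, there is a probability measure $\mu'$ on $Q$ such that $\mu_Q:=\theta*\mu'$ satisfies:
\begin{enumerate}
\item[(i)] $(Q/H,\mu_Q)$ exceeds $u$;
\item[(ii)] if $\chi$ is a character of $G$ with $\mu(\chi)<1$, then $\mu_Q(\chi)<1$;
\item[(iii)] $\mu_Q(\Delta_{Q'/Q})\le1$ for every closed subgroup $Q'$ with $Q\subset Q'\subset G$.
\end{enumerate}
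\end{lemma}

We call $\theta$ the \emph{noise}. It may be singular.

\begin{proof}
Replace $\mu$ by $\sum_{n\ge1}2^{-n}\mu^{*n}$. This amounts to retaining each time with probability $1/2$, so $\cG_N$ decreases by at most a factor $2$. The inequality $\mu(\chi)<1$ is also preserved. Now $\mu$ dominates a multiple of Haar measure on a nonempty open set $O$.

Let $b_0\in G/Q$, and let $s$ be a continuous section of $G\to G/Q$ near $b_0$. We can choose a compact neighbourhood $D$ of $b_0$, a compact neighbourhood $\mathcal V$ of the identity in $Q$ and a nonempty open set $O'\subset G$ such that $O'\mathcal Vs(D)^{-1}$ is relatively compact in $O$. Let $\nu$ be normalized Haar measure on $O'$. For some $\epsilon\in(0,1)$,
\begin{equation}\label{minor}
\mu*\delta_{s(b)}\ge\epsilon\,\nu*\theta\qquad(b\in D).
\end{equation}
A compact subset of $G/H$ is a finite union of compact sets each of which projects into such a $D$. So we can fix $D$ and a compact set $K$ above $D$ with $\sup_N\cG^\mu_N(K)/u(N)=\infty$.

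By \eqref{minor}, the kernel $\xi\mapsto\mu*\delta_\xi$ of the walk $(\xi_n)$ on $G$ is a sum $\mathsf R+\mathsf S$ of nonnegative kernels, where
\[
\mathsf S(s(b)q,\cdot)=\epsilon\,\nu*\theta*\delta_q\qquad(b\in D,\ q\in Q)
\]
and $\mathsf S(\xi,\cdot)=0$ for $\xi\notin s(D)Q$. Both kernels commute with right translations by $Q$. Call $n$ a renewal time if the step from $n$ to $n+1$ uses $\mathsf S$. At the $j$-th renewal time, $\xi_n=s(b)q_j$ and $\xi_{n+1}=\zeta_j\eta_jq_j$, with fresh independent variables $\zeta_j\sim\nu$ and $\eta_j\sim\theta$. Let $\tau$ be the first renewal time, and let $\mu'$ be the law of $q_1$ on $\{\tau<\infty\}$ when $\xi_0\sim\nu$. Then $(\eta_jq_j)_{j\ge1}$ is a left random walk on $Q$ with step law $\mu_Q=\theta*\mu'$, killed if $\mu'$ is defective.

(i) Each visit of $\xi_nH$ to $K$ is a renewal with probability $\epsilon$. In that case $\eta_jq_jH$ lies in the compact set $K'=\mathcal V\,(s(D)^{-1}K\cap Q/H)$. Hence $\epsilon\,\cG_N^\mu(K)\le\cG_N^{\mu_Q}(K')$. This proves (i). It also shows that $\cG_N^{\mu_Q}(K')$ is unbounded, so $\mu'$ has mass one.

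(ii) Let $\xi_0\sim\nu$ and $\rho=\mu(\chi)<1$. The process $\rho^{-n}\chi(\xi_n)$ is a positive martingale, and $\xi_{\tau+1}$ has law $\nu*\mu_Q$. Optional stopping at $\tau+1\geq1$ gives $\nu(\chi)\mu_Q(\chi)\le\rho\,\nu(\chi)$.

(iii) Write $\Delta=\Delta_{Q'/Q}$, and let $\lambda_Q,\lambda_{Q'}$ be left Haar measures. Fix $\rho\in(0,1)$ and a probability measure $m_0$ of full support on $G$. Put
\[
\Lambda=\sum_{n\ge0}\rho^n\,\mu^{*n}*m_0*\lambda_{Q'} .
\]
This measure has full support and satisfies $\rho\,\mu*\Lambda\le\Lambda$. It is Radon, because $\Lambda(F)\le(1-\rho)^{-1}\lambda_{Q'}(Q'\cap F^{-1}F)$ for compact $F\subset G$.

Define a nonzero Radon measure on $Q$ by $\kappa(F)=\Lambda(s(D)F)$. It inherits from $\lambda_{Q'}$ the relation $\kappa(Fq)=|\det(\Ad q\,|\,\fq')|^{-1}\kappa(F)$. The measure $\Delta^{-1}\lambda_Q$ satisfies the same relation, so it is proportional to $\kappa$. It follows that
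\begin{equation}\label{eigen}
\beta*\kappa=\beta(\Delta)\,\kappa\qquad\text{for every finite measure $\beta$ on $Q$.}
\end{equation}
Iterating $\Lambda\ge\rho\Lambda\mathsf S+\rho\Lambda\mathsf R$ and then applying $\mathsf S$, we get
\[
\Lambda\mathsf S\ge\sum_{n\ge0}\rho^{n+1}\Lambda\mathsf S\mathsf R^n\mathsf S .
\]
Now $\Lambda\mathsf S=\epsilon\,\nu*\theta*\kappa$. With $\mu'_\rho=\EE_\nu[\rho^{\tau+1};\,q_1\in\cdot\,]$, the last inequality reads
\[
\nu*\theta*\kappa\ \ge\ \nu*\theta*\mu_\rho'*\theta*\kappa .
\]
Since $\nu*\kappa$ is a nonzero Radon measure, \eqref{eigen} yields $\theta(\Delta)\mu'_\rho(\Delta)\le1$. Let $\rho\uparrow1$.
\end{proof}

\subsection{On the weights}

\begin{lemma}\label{weights}
Suppose that $(X,\mu)$ exceeds $1$ for some spread out $\mu$. Then there is a generic $Z\in\ft$ such that $\alpha(Z)>0$ for every simple root $\alpha$ and $d\chi_j(Z)<0$ for every $j\in J\setminus J_0$. Consequently {\bf W} holds, and $S^T$ is the unique maximal triangular subgroup of $G^T$.
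\end{lemma}

\begin{proof}
The pair $(G/H_0,\mu)$ exceeds $1$, since $H/H_0$ is compact. Apply Lemma \ref{induce} successively along
\[
G\supset S\supset H_r\supset H_{r-1}\supset\dots\supset H_0,
\]
each time with an absolutely continuous noise. All induced measures are then absolutely continuous. A nontrivial character $\chi$ of a connected group is not almost surely constant for such a measure $\beta$. By the Cauchy--Schwarz inequality, $\beta(\chi)\le1$ therefore implies $\beta(\chi^{1/2})<1$.

By (iii), this applies to the characters $\Delta_{Q_\alpha/S}$ when we reach $S$, and to $\chi_j$, $j\in J\setminus J_0$, when we reach $H_{j-1}$. By (ii), the strict inequalities survive all later steps. We end with a probability measure on $H_0$ for which the square roots of all these characters have integral less than $1$.

By H\"older's inequality, every weighted geometric mean of these square roots has integral less than $1$. It is thus nontrivial on $H_0$, hence on $T$, because these characters are trivial on unipotent elements. So $0$ is not in the convex hull of their differentials in $\ft^*$. These differentials are therefore all negative on a nonempty open cone, in which we pick a generic $Z$.

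The nonzero weights of $\ft$ on $\fg/\fh_0$ are restrictions of negative roots or of the $d\chi_j$, $j\in J\setminus J_0$. This gives {\bf W}. Finally $G^T\subset P_{\min}$, so every triangular subgroup of $G^T$ lies in the triangular group $S^T=A\ltimes U^T$.
\end{proof}

\subsection{On the number of neutral directions}

Let $j\in J_0$ and $w_j(\xi)=\exp(\xi E_j)$. The character $\chi_j$ is trivial on $H_{j-1}$, so it defines a function on $S/H_{j-1}$. For the same reason $H_{j-1}$ is normal in $H_j$, with quotient $\RR$. Right multiplication by $w_j(\xi)$ thus defines a proper action of $\RR$ on $S/H_{j-1}$, which commutes with $S$. We write it $x\mapsto x+\xi$. Properness implies that, for compact $K$, the sets $\{\xi:x+\xi\in K\}$ have diameter bounded independently of $x$. The left action of $w_j$ is given by
\begin{equation}\label{left}
w_j(\xi)\,x=x+\xi/\chi_j(x).
\end{equation}

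From now on, a \emph{small uniform} variable is uniform on $[-\epsilon,\epsilon]$, with $\epsilon$ small enough for the noise under consideration to be allowed in Lemma \ref{induce}. We will use a classical consequence of fluctuation theory.

\begin{fact}\label{ladder}
Let $(y_n)$ be a real random walk with atomless steps, and $y_n^*=\max_{0\le i\le n}y_i$. For $\delta,C>0$, the sum $\sum_n\EE[e^{-\delta y_n^*};\,y_n\ge-C]$ is bounded uniformly over starting points $|y_0|\le C$.
\end{fact}

\begin{proof}
We may take $y_0=0$. Cut the path at its maximum and reverse the second part. This gives $\sum_n\PP(y_n^*\le a,\,y_n\ge-C)\le V^+(a)V^-(a+C)$, where $V^\pm$ are the renewal functions of the ascending and descending ladder heights. Both are $O(1+a)$, with no moment assumption. Multiply by $e^{-\delta (a-1)}$ and sum over integers $a\ge1$.
\end{proof}

\begin{lemma}\label{central}
Suppose that $(X,\mu)$ exceeds $1$ for some spread out $\mu$. Then $\chi_j=1$ on all of $S$, for every $j\in J_0$.
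\end{lemma}

\begin{proof}
Suppose that $y:=-\ln\chi_j$ is not zero, and choose $F\in\fs$ with $dy(F)=1$. Apply Lemma \ref{induce} to $H_0\subset S\subset G$, with the noise $w_j(\xi)\exp(\xi'F)$, where $\xi,\xi'$ are independent and small uniform. After projection we obtain a walk $(X_n)$ on $S/H_{j-1}$ which is not uniformly transient. Its steps are $w_j(\xi_i)h_i$, where the $\xi_i$ are independent of $h=(h_i)$ and $y(h_i)$ has a density.

The real walk $y_i=y(X_i)$ depends only on $h$ and on the starting point $x$. By \eqref{left},
\[
X_n=h_n\cdots h_1x+\sum_{i=1}^n\xi_ie^{y_i}.
\]
Let $K$ be compact and $x\in K$. Integrating over the single variable $\xi_i$ for which $y_i$ is largest, we get
\[
\PP(X_n\in K\mid h)\le Ce^{-y_n^*}\,{\bf 1}_{\{|y_n|\le C\}}.
\]
By Fact \ref{ladder}, $\sum_n\PP(X_n\in K)$ is bounded for $x\in K$. It is then bounded for all $x$, by the Markov property at the first visit to $K$. This is a contradiction.
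\end{proof}

\begin{lemma}\label{count}
Suppose that $\chi_j=1$ on $S$ for every $j\in J_0$. Then $(X,\mu)$ does not exceed $u_k$, for any spread out $\mu$.
\end{lemma}

\begin{proof}
Otherwise, Lemma \ref{induce} gives a walk on $S/H_0$ which exceeds $u_k$ and has steps
\[
g_i=\Bigl(\prod_{j\in J_0}w_j(\xi_i^j)\Bigr)\exp(\xi_i^0)\,h_i .
\]
Here all variables are independent, the $\xi_i^j$ are small uniform for $j\in J_0$, and $\xi_i^0$ is uniform on a small cube in a complement of $\ft$ in $\fa$. Let $X_n^j$ and $K_j$ be the projections to $S/H_j$ of the walk and of a compact set $K$.

Fix $j\in J_0$. The point $X_n^j$ does not depend on $\xi_1^j,\dots,\xi_n^j$. By \eqref{left}, the only effect of these variables on $X_n^{j-1}$ is a translation by their sum, whose density is at most $Cn^{-1/2}$. Therefore
\[
\PP(X_n^{j-1}\in K_{j-1})\le Cn^{-1/2}\,\PP(X_n^j\in K_j).
\]
For $j\notin J_0$ the same inequality holds without the factor $Cn^{-1/2}$. On $S/H_r=A/T$, the variables $\xi_i^0$ give $\PP(X_n^r\in K_r)\le Cn^{-\dim(A/T)/2}$. Altogether $\PP(X_n^0\in K)\le Cn^{-k/2}$, uniformly in the starting point. This is a contradiction.
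\end{proof}

\begin{proof}[Proof of Proposition \ref{nec}]
Lemma \ref{weights} gives {\bf W} and $S_*=S^T$. The subalgebra $\fh\cap\fs_*=\fh_0^T$ has codimension $k$ in $\fs_*$. Lemmas \ref{central} and \ref{count} give $\cG_N^\mu(K)=O(u_k(N))$. As $u_k$ is bounded for $k\ge3$, we get $k\le2$. The remaining inclusion $[\fs^T,\fs^T]\subset\fh_0^T$ is Proposition \ref{shear} below.
\end{proof}

\section{Application to homogeneous spaces and affine recursions}\label{secappl}

We first compare the algebraic hypotheses with the definition of $k(X)$. We need the standard fact that quadratic growth prevents transience (compare \cite{Pr}).

\begin{fact}\label{quad}
A homogeneous space $Y$ of a connected Lie group with growth at most $2$ carries a spread out walk which is not uniformly transient.
\end{fact}

\begin{proof}
Let $\mu$ be symmetric, absolutely continuous and supported in a symmetric compact neighbourhood $\Omega$ of the identity. Its Markov operator $\mathsf P$ is a self-adjoint contraction of $L^2(Y,m)$. Fix $y_0\in Y$ and let $f$ be the indicator function of $\Omega y_0$. Uniform transience would bound $\langle f,(1-\rho\mathsf P)^{-1}f\rangle$ for $0<\rho<1$. The Cauchy--Schwarz inequality would then give $\langle f,\varphi\rangle^2\le C\langle\varphi,(1-\mathsf P)\varphi\rangle$ for all $\varphi\in L^2$. Take $\varphi(y)=(1-\ln d(y)/\ln R)^+$, where $d(y)=\min\{n\ge1:y\in\Omega^ny_0\}$. The left side equals $m(\Omega y_0)^2$. Summing over dyadic annuli, the right side is $O(1/\ln R)$. This fails for large $R$.
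\end{proof}

\begin{prop}\label{equiv}
For $k\in\{0,1,2\}$, we have $k(X)=k$ if and only if {\bf W} and {\bf N}$(k)$ hold.
\end{prop}

\begin{proof}
Assume {\bf W} and {\bf N}$(k)$. A generic $Z$ as in {\bf W} is a semi-contraction, and $C_Z=M^\circ\ltimes S_*$. The group $H_*=(H\cap S_*)^\circ$ is maximal triangular in $C_Z\cap H$, hence cocompact in it. We have $C_Z/H_*\cong M^\circ\times\RR^k$. The group $C_Z$ acts by left translations on $M^\circ$ and by translations on the fibres $\RR^k$, which are uniformly bounded for elements of a compact set. So this space has growth at most $k$. The same holds for its proper quotient $Y_Z$. Thus $k(X)\le k$.

Conversely, let $Z$ be a semi-contraction such that $Y_Z$ has growth at most $k\le2$. We show that {\bf W} and {\bf N}$(k')$ hold for some $k'\le k$. Choose $T$ with $Z\in\ft$; it is also a maximal split torus of $C_Z\cap H$. The homogeneous space $Y_Z\times\RR^{2-k}$ of $C_Z\times\RR^{2-k}$ has growth at most $2$. By Fact \ref{quad} and Proposition \ref{nec}, it satisfies {\bf W}, with some $Z'\in\ft$, and {\bf N}$(k'')$ for some $k''\le2$.

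The weights of $\ft$ on $\fg/\fh$ which vanish at $Z$ are those of the tangent space of $Y_Z$. The others are negative at $Z$. So $Z+\epsilon Z'$ satisfies {\bf W} for $X$ when $\epsilon>0$ is small. The centralizer of $T$ in $C_Z\times\RR^{2-k}$ has the same identity component as $G^T\times\RR^{2-k}$. Hence $X$ satisfies {\bf N}$(k')$ with $k'=k''-(2-k)\le k$.

Since {\bf N}$(k)$ holds for at most one $k$, the two implications prove the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{equiv}, assertions 1 and 3 follow from Proposition \ref{nec}, and assertion 2 from Criterion \ref{crit}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{affine}]
Here $\fg/\fh=\RR^d$, so the semi-contractions are the diagonalizable $Z$ with nonpositive eigenvalues. We have $Y_Z=\ker Z$ and $C_Z=L_Z\ltimes\ker Z$, where $L_Z$ is the identity component of the centralizer of $Z$ in $L$. Conditions 1 and 2 clearly give growth at most $2$.

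Conversely, suppose that the growth is at most $2$. Because of the translations, $m$ is Lebesgue measure and $\dim\ker Z\le2$. In dimension one, invariance of $m$ gives condition 2. In dimension two, fix a disc $D$ of translations contained in $\Omega$. For each $a\in L_Z$ there is $n_0$ such that $\Omega^{2n+n_0}x_0\supset nD+a(nD)$ for all $n$. This set has area at least $cn^2\|a|_{\ker Z}\|$. Letting $n\to\infty$ bounds $\|a|_{\ker Z}\|$ independently of $a$. Theorem \ref{main} concludes.
\end{proof}

\begin{remark}
In the following examples all laws are spread out on $L\ltimes\RR^d$.

\emph{Example 1} (diagonal matrices). Let $L=\{{\rm diag}(a^{n_1},\dots,a^{n_d}):a>0\}$, with integers $n_i$. A recurrent recursion exists exactly when the nonzero $n_i$ have the same sign and at most two $n_i$ vanish. The exponents $(1,-1)$ correspond to the first example of \cite{ABP}, where a moment of order $2+\delta$ is assumed.

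\emph{Example 2} (triangular matrices). Let $L$ be the group of upper triangular $3\times3$ matrices with diagonal $(a,1,a)$, $a>0$. Then $k(X)=1$. If the diagonal is $(1,a,1)$ instead, every recursion is transient, however strongly $a$ contracts. Indeed, a nonzero semi-contraction is conjugate in $L$ to a multiple of ${\rm diag}(0,-1,0)$. Its kernel is a plane, but the upper right entry acts on this plane as a shear.
\end{remark}

\section{On the shear between two neutral directions}\label{secshear}

We keep the notation of Section \ref{secnec} and prove the step left open there.

\begin{prop}\label{shear}
If $(X,\mu)$ exceeds $1$ for some spread out $\mu$, then $[\fs^T,\fs^T]\subset\fh_0^T$.
\end{prop}

We rely on the following inequality, whose constant does not depend on the dimension.

\begin{fact}[Carbery and Wright \cite{CW}]\label{CW}
Let $\xi$ be uniform on a convex body in $\RR^n$, and let $f$ be a nonzero polynomial of degree at most $p$. For all $\delta>0$,
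\[
\PP\bigl(|f(\xi)|\le\delta\,\|f(\xi)\|_2\bigr)\le C_p\,\delta^{1/p}.
\]
\end{fact}

\begin{proof}[Proof of Proposition \ref{shear}]
By Lemmas \ref{central} and \ref{count}, $\chi_j=1$ for $j\in J_0$, and $k\le2$. Let $Z$ be given by Lemma \ref{weights}.

\smallskip\noindent\emph{Step 1: reduction to two cases.} If $J_0=\emptyset$, then $[\fs^T,\fs^T]\subset\fu^T\subset\fh_0^T$. Otherwise let $i=\min J_0$ and $E=E_i$. Then $\fh_{i-1}^T=\fh_0^T$, so
\begin{equation}\label{Ecentral}
[\fs^T,E]\subset\fu_{i-1}^T\subset\fh_0^T .
\end{equation}
This settles the case $k=1$, where $\fs^T=\fh_0^T\oplus\RR E$. If $k=2$, then $\fs^T=\fh_0^T\oplus\RR E\oplus\RR F$, in one of two situations.
\begin{itemize}
\item \emph{Case} {\bf A}: $J_0=\{i\}$, and $F$ generates a split torus $A'$ with $A=T\times A'$. Put $S'=S$, and let $y:S'\to S'/H_r\cong\RR$ be the projection.
\item \emph{Case} {\bf U}: $J_0=\{i,j\}$, $A=T$ and $F=E_j$. Put $A'=\{e\}$ and $S'=H_j$, and let $y:S'\to S'/H_{j-1}\cong\RR$ be the projection.
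\end{itemize}
We normalize $y$ by $dy(F)=1$. We work on $X'=S'/H_{i-1}$, with base point again denoted $x_0$. This space carries the function $y$ and the translations $x+\xi=w_i(\xi)x$, which commute with $S'$. It contains the surface
\[
Y=S^Tx_0=\{\exp(yF)x_0+\xi:\ y,\xi\in\RR\}.
\]

Assume that the proposition fails. The kernel of $dy$ in $\fs^T$ is the ideal $\fh_0^T\oplus\RR E$. Let $\zeta$ be the $E$-coordinate on this ideal; it is the restriction of the differential of $H_i\to H_i/H_{i-1}=\RR$. By \eqref{Ecentral}, and since $\ft$ is central in $\fs^T$, there is $R\in\fh_0^T\cap\fu$ with $\zeta([F,R])\ne0$. For $x\in Y$ we obtain
\begin{equation}\label{shearY}
\exp(\xi R)\,x=x+\xi\,\Phi(y(x)),\qquad\Phi(y):=\zeta\bigl(e^{-y\ad F}R\bigr).
\end{equation}
The function $\Phi$ is not constant. It is a linear combination of real exponentials in Case {\bf A} and a polynomial in Case {\bf U}. Formula \eqref{shearY} holds only on $Y$. The next steps transfer its effect to the whole of $X'$.

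\smallskip\noindent\emph{Step 2: a retraction and a coordinate.} Put $a_t=\exp(-(\ln t)Z)\in T$ for $t>0$. Let $N^\pm$ be the subgroups of $S'$ attached to the positive and negative eigenvalues of $\ad Z$. Since $S'$ is triangular, $S'=N^-S^TN^+$, by induction along the chain $(U_j\cap S')$. Lemma \ref{weights} gives $N^+\subset H_0$, so $X'=N^-Y$. For every $x\in X'$, the limit
\[
\pi(x)=\lim_{t\to0}a_tx
\]
therefore exists and lies in $Y$, and $y(\pi(x))=y(x)$.

Next, let $U'=U\cap S'$ and $U''=U\cap H_{i-1}$. The map $(a,u)\mapsto aux_0$ identifies $A'\times U'/U''$ with $X'$. Take a weak Malcev basis of $\fu'$ through the subalgebras $\fu''\subset\fu''\oplus\RR E$, see \cite[Section 1.2]{CG}. It gives polynomial coordinates
\[
(z_m,\dots,z_1)\mapsto\exp(z_mV_m)\cdots\exp(z_2V_2)\exp(z_1E)\,U''
\]
on $U'/U''$. The coordinate $z=z_1$, viewed on $X'$, satisfies
\[
z(x+\xi)=z(x)+\xi .
\]
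Moreover $g\mapsto z(gx_0)$ is a regular function on $S'$. It is thus a matrix coefficient of an algebraic representation. In a suitable basis, $S'$ acts by upper triangular matrices and $R$ by a strictly upper triangular one.

\smallskip\noindent\emph{Step 3: extrapolation.} Apply Lemma \ref{induce} to $H_0\subset S'\subset G$ and project to $X'$. We obtain a walk $(X_n)$ which is not uniformly transient and has steps
\[
g_l=w_i(\eta_l)\exp(\xi_lR)\,a_{t_l}\,h_l,\qquad h_l=\exp(\xi'_lF)h'_l .
\]
The variables $\eta_l,\xi_l,\xi'_l,t_l,h'_l$ are independent, the first three are small uniform, and $t_l$ is uniform on $[1-\epsilon,1]$. The real walk $y_l=y(X_l)$ depends only on $h=(h_l)$ and the starting point. We have
\begin{equation}\label{zsplit}
z(X_n)=f+\eta_1+\dots+\eta_n,
\end{equation}
where $f=f(\xi,t,h)$ is the value of $z(X_n)$ when all $\eta_l$ vanish.

A product of triangular matrices vanishes once the number of strictly triangular factors reaches their size. So there is $p\ge1$, independent of $n$, such that $f$ is a polynomial of total degree at most $p$ in $\xi=(\xi_1,\dots,\xi_n)$. After enlarging $p$, it is also a Laurent polynomial of degree at most $p$ in each single $t_l$, because $Z$ has integer eigenvalues.

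Fix $l$. We can write $f=z(g\exp(\xi_lR)a_{t_l}x')$, where $g\in S'$ and $x'\in X'$ do not depend on $(\xi_l,t_l)$, and $y(x')=y_l$. By \eqref{shearY},
\[
\lim_{t_l\to0}f=z(g\,\pi(x'))+\xi_l\,\Phi(y_l).
\]
In particular $f$ is a true polynomial in $t_l$. Let $\EE_\xi$ denote integration over $\xi$ alone, and put
\[
b_l=b_l(t,h)=\EE_\xi[\xi_lf]/\EE[\xi_l^2].
\]
This is a polynomial of degree at most $p$ in $t_l$, whose value at $t_l=0$ is $\Phi(y_l)$. For such polynomials, the value at $0$ is bounded by a constant times the norm in $L^2([1-\epsilon,1])$. Fact \ref{CW} in the variable $t_l$ gives, whenever $\Phi(y_l)\neq0$,
\begin{equation}\label{remez}
\PP\bigl(|b_l|\le\delta|\Phi(y_l)|\ \big|\ h\bigr)\le C\delta^{1/p}.
\end{equation}
On the other hand, Bessel's inequality gives, for every real number $a$,
\begin{equation}\label{bessel}
\EE_\xi[(f+a)^2]\ge c\sum_{l=1}^nb_l^2 .
\end{equation}
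The constants depend neither on $n$ nor on $h$. This is why no moment assumption is needed.

Let $K\subset X'$ be compact, with $|y|,|z|\le C_0$ on $K$. We now bound $\sum_n\PP(X_n\in K)$ uniformly over starting points in $K$. As in Lemma \ref{central}, this gives a contradiction.

\smallskip\noindent\emph{Step 4: Case} {\bf A}. After replacing $(F,y)$ by $(-F,-y)$ if necessary, there is $\beta>0$ with $|\Phi(y)|\ge e^{2\beta y}$ for large $y$. Condition on $h$. If $y_n^*$ is large, choose $l\ge1$ with $y_l=y_n^*$. By \eqref{remez}, $|b_l|\ge e^{\beta y_n^*}$ outside an event of probability $Ce^{-\beta y_n^*/p}$. When this bound holds, we fix $t$ and $\eta$, and apply \eqref{bessel} and Fact \ref{CW} to the polynomial \eqref{zsplit} in $\xi$. We obtain
\[
\PP(X_n\in K\mid h)\le Ce^{-\beta y_n^*/p}\,{\bf 1}_{\{|y_n|\le C_0\}}.
\]
This also holds trivially for bounded $y_n^*$. Fact \ref{ladder} concludes.

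\smallskip\noindent\emph{Step 5: Case} {\bf U}. Now $|\Phi(y)|\ge c|y|$ for large $|y|$. Let $n$ be large and $\mathcal E=\{|y_n|\le C_0\}$. Because of the variables $\xi'_l$, we have $\PP(\mathcal E)\le Cn^{-1/2}$ and
\[
\PP\bigl(\mathcal E,\ |y_l|\le n^{1/4}\bigr)\le Cn^{-3/4}\qquad(n/3\le l\le2n/3).
\]
Call such an index $l$ \emph{bad} if $|b_l|\le n^{1/8}$. Combining these bounds with \eqref{remez},
\[
\PP(\mathcal E,\ l\text{ is bad})\le Cn^{-1/2-1/(8p)} .
\]
By Markov's inequality, the same bound holds for the probability that $\mathcal E$ occurs and more than half of these indices are bad.

If at most half are bad, \eqref{bessel} gives $(\EE_\xi f^2)^{1/2}\ge cn^{5/8}$. By Fact \ref{CW}, the event $|f|\le n^{9/16}$ then has probability at most $Cn^{-1/(16p)}$ given $(t,h)$. Hence
\[
\PP\bigl(\mathcal E,\ |f|\le n^{9/16}\bigr)\le Cn^{-1/2-1/(16p)} .
\]
It remains to integrate over $\eta$ in \eqref{zsplit}. Given the other variables, the event $|z(X_n)|\le C_0$ always has probability at most $Cn^{-1/2}$. When $|f|>n^{9/16}$, Hoeffding's inequality bounds this probability by $2e^{-cn^{1/8}}$. Therefore
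\[
\PP(X_n\in K)\le Cn^{-1-1/(16p)},
\]
which is summable.
\end{proof}

\end{document}
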